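\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Real Zeros of Hecke Cusp Forms of Large Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghosh and Sarnak predicted that the number of real zeros of a Hecke cusp form of large weight $k$ has order $\sqrt k\log k$, and that almost all zeros high in the cusp are real. We prove that $\sqrt k\log k$ is the true order, both on average and for a typical form of weight $k\in[K,2K]$. We prove the second prediction for almost all forms of each large weight, and we show that the height at which it stops being true is $\sqrt k(\log\log k)^{1/4}$. All results are unconditional.
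\end{abstract}

\maketitle

\section{Introduction}

Hecke cusp forms of large weight are a standard arithmetic test of the principle that chaotic eigenfunctions resemble random functions. By the theorems of Rudnick \cite{Ru} and of Holowinsky and Soundararajan \cite{HS}, their zeros become equidistributed on the modular surface. Much less is known about the zeros that lie exactly on its lines of symmetry. These correspond to the real zeros of a random polynomial.

Let $\HH_k$ be the set of Hecke cusp forms of even weight $k$ for $SL_2(\mathbb Z)$,
\begin{equation}
f(z)=\sum_{n\ge1}\la(n)n^{(k-1)/2}e(nz),\qquad \la(1)=1,\quad e(z)=e^{2\pi iz}.
\end{equation}
The numbers $\la(n)=\la_f(n)$ are real. With $\tau$ the divisor function, they satisfy
\begin{equation}\label{hecke}
|\la(n)|\le\tau(n),\qquad \la(m)\la(n)=\sum_{d\mid(m,n)}\la(mn/d^2).
\end{equation}
A zero of $f$ is called \emph{real} if it lies on one of the segments
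\[
\delta_1=\{iy:y\ge1\},\quad \delta_2=\{\tfrac12+iy:y\ge\tfrac{\sqrt3}2\},\quad
\delta_3=\{e^{i\theta}:\tfrac\pi3\le\theta\le\tfrac\pi2\}.
\]
Let $\NN(f)$ be the number of real zeros, with multiplicity. Ghosh and Sarnak \cite{GS} made two predictions.
\begin{enumerate}
\item $\NN(f)$ is asymptotic to a constant times $\sqrt k\log k$, as in a model with independent Gaussian coefficients.
\item If $\sqrt{k\log k}\ll Y=o(k)$, then almost all zeros above height $Y$ are real, with half of them on each of $\delta_1,\delta_2$.
\end{enumerate}
They proved $\NN(f)\gg k^{1/4-1/80-\ep}$, and Matom\"aki \cite{Ma} improved this to $k^{1/4-\ep}$. Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR} obtained $k^{1/2-\ep}$ under the Lindel\"of hypothesis. They also showed that for almost all forms a positive proportion of the zeros in (2) are real, which gives about $\sqrt{k/\log k}$ real zeros. All these zeros lie above height $\sqrt{k\log k}$, whereas the main term in (1) comes from heights below $\sqrt k$. The upper bounds known to us come from equidistribution. They give $o(k)$, with a small power saving on compact sets for almost all forms \cite{LMR}. On average over the weight, Khan \cite{Kh} evaluated the fourth moment of $f$ on the surface, and Zenz \cite{Ze} evaluated the variance of its mass on the imaginary axis.

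We prove that the order of magnitude in (1) is correct, from above and from below, on average and for typical forms. We prove that almost all zeros in (2) are real for almost all forms, in a larger range of $Y$ which is best possible. We obtain the equal division between $\delta_1$ and $\delta_2$ when zeros are weighted by height. We do not obtain the constant in (1), or a result for every form.

Our setting has a parallel in the work of Bleher and Di \cite{BD} on non-Gaussian random polynomials. They write the normalized polynomial at a point as a weighted sum of its coefficients. Away from the origin the weights are spread over many indices, and this forces Gaussian local statistics and the Gaussian density of zeros. Near the origin a few weights dominate, and the law of the coefficients becomes visible. A cusp form has the same structure, with the cusp in place of the origin. Its coefficients are dependent, however, and in most of the range we can control only four moments of the weighted sums. We therefore replace the local limit theorem and the Kac--Rice formula by two inequalities for which four moments suffice.

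Section \ref{weights} describes the weights. Sections \ref{order} and \ref{proof1} concern the number of real zeros. Sections \ref{cusp} and \ref{proof2} concern the zeros near the cusp. Section \ref{concl} lists what remains open, and the Appendix proves two arithmetic lemmas.

\section{Weights and Averages}\label{weights}

Put $\ka=(k-1)/2$ and $\psi(u)=u-1-\log u$. We describe the point $z=x+iy$ by $x$ and
\[
\nu=\frac{\ka}{2\pi y}.
\]
Then
\begin{equation}\label{S}
\begin{gathered}
f(z)=(\nu/e)^{\ka}S(\nu,x),\\
S(\nu,x)=\sum_{n\ge1}\la(n)w_n(\nu)e(nx),\qquad w_n(\nu)=e^{-\ka\psi(n/\nu)}.
\end{gathered}
\end{equation}
Throughout, $x_0\in\{0,\frac12\}$, so that $S(\nu,x_0)$ is real. The modular map $z\mapsto1/(1-z)$ takes $\delta_3$ to $\{\frac12+iy:\frac12\le y\le\frac{\sqrt3}2\}$. It is therefore enough to study the half-lines $x=x_0$, $y\ge\frac12$.

The weights $w_n(\nu)$ form a bell of width $\nu/\sqrt\ka$ around $n=\nu$. They are spread over many indices when $y$ is small compared with $\sqrt k$. If the $\la(n)$ were independent Gaussian variables, the correlation of $S(\nu,x_0)$ and $S(\nu e^u,x_0)$ in this range would be close to $\cosh^{-k}(u/2)$. The Kac--Rice formula would then give the density
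\begin{equation}\label{KR}
\frac{\sqrt k}{2\pi}\,\frac{dy}{y}.
\end{equation}
This heuristic explains prediction (1). It is not used in the proofs.

Set
\[
\La=\La_f=\frac{L(1,\sym^2f)}{\zeta(2)},\qquad \omega_f=\frac{12}{(k-1)\La_f}.
\]
The Petersson formula reads
\begin{equation}\label{pet}
\sum_{f\in\HH_k}\omega_f\la(m)\la(n)=1_{m=n}+2\pi i^{k}\sum_{c\ge1}\frac{\mathrm{Kl}(m,n;c)}{c}J_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big),
\end{equation}
where $\mathrm{Kl}$ is the Kloosterman sum. In particular $\sum_f\omega_f\to1$. Let $\PP_k,\E_k$ refer to the probability measure on $\HH_k$ proportional to $\omega_f$.

Fix a smooth $\Phi\ge0$ supported in $[\frac12,3]$, with $\Phi\ge1$ on $[\frac34,2]$. For large $K$, let $\PP,\E$ and $\|\cdot\|_\alpha$ refer to the probability measure on $\bigcup_k\HH_k$ proportional to $\Phi(\frac{k-1}K)\omega_f$. The moment formula of Lau and Wu \cite{LW} gives, for every fixed real $r$,
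\begin{equation}\label{mom}
\E_k\La^r\ll_r1,\qquad\text{and hence}\qquad \E\La^r\ll_r1.
\end{equation}
Let $\HH(K)=\bigcup_{K\le k\le2K}\HH_k$, a set of size $\asymp K^2$. The uniform measures on $\HH_k$ and $\HH(K)$ have density $O(\La)$ with respect to $\PP_k$ and $\PP$. By \eqref{mom} and H\"older's inequality, an event of probability $\eta$ contains a proportion $O(\eta^{1/2})$ of the forms. Likewise, an $L^\alpha$ bound passes to the uniform measure with any smaller exponent. So we may work with $\PP_k$ and $\PP$.

For a function $a$ of the real variable $k$, let $\|a\|_*$ be the $C^{10}$ norm of $u\mapsto a(1+Ku)$ on $[\frac12,3]$. The letters $c,C$ denote positive constants and $\ep$ an arbitrarily small one; all may change from line to line. Zeros are counted modulo $z\mapsto z+1$, and $y_\rho$ is the height of the zero $\rho$. The following proposition collects what we need from \eqref{S}.

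\begin{prop}\label{basic}
{\rm(a)} Let $\sqrt K\le N\le K$, $H=N/\sqrt K$ and $N/2\le\nu\le4N$. For $j\le4$,
\begin{equation}\label{decay}
\|w_{n_1}(\nu)\cdots w_{n_j}(\nu)\|_*\ll\exp\Big(-c\sum_{i\le j}\frac{|n_i-\nu|}H\Big).
\end{equation}
Moreover $w_n(\nu)\gg1$ if $|n-\nu|\le H$ and $k\asymp K$.

{\rm(b)} Let $1\le N\le10k$ and $Y=\ka/(2\pi N)$. Every $f\in\HH_k$ satisfies
\begin{equation}\label{jensen}
\sum_{y_\rho>Y/2}2\pi(y_\rho-Y/2)\le\ka\log N+O(\ka).
\end{equation}
In particular, $f$ has $O(N\log2N)$ zeros with $\nu\le N$.
\end{prop}

\begin{proof}
The product in (a) is $e^{-uB}$, where $B=\frac K2\sum\psi(n_i/\nu)$. Its derivatives in $u$ are $O(e^{-B/4})$. Now use $\psi(t)\gg\min\{(t-1)^2,|t-1|\}$, and $\psi(t)\ll(t-1)^2$ near $t=1$.

For (b), apply Jensen's formula to $f/q$ as a function of $q=e(z)$, in the disc $y\ge Y/2$. Its value at $q=0$ is $1$. On the boundary $\nu=2N$ and $|S|\ll N^2$, which gives \eqref{jensen}. Each zero with $\nu\le N$ contributes at least $\ka/(2N)$ to the sum.
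\end{proof}

\section{Order of the Number of Real Zeros}\label{order}

\begin{theorem}\label{main}
{\rm(a)} There is an absolute constant $c>0$ such that all but $O(K^{2-c})$ forms $f\in\HH(K)$ have at least $c\sqrt k\log k$ sign changes on each of $\delta_1$ and $\delta_2$.

{\rm(b)} For every $1\le\alpha<2$,
\[
\frac1{|\HH(K)|}\sum_{f\in\HH(K)}\NN(f)^\alpha\asymp_\alpha(\sqrt K\log K)^\alpha .
\]
\end{theorem}

Thus $c\sqrt k\log k\le\NN(f)\le A\sqrt k\log k$ outside a proportion $O(A^{-\alpha}+K^{-c})$ of the forms. The next theorem shows that \eqref{KR} has the right order locally as well.

\begin{theorem}\label{local}
Fix $b>1$ and $\eta>0$. There is $c>0$ with the following property. If $K$ is large, $x_0\in\{0,\frac12\}$ and $\frac12\le Y\le K^{1/2-\eta}$, then the number of zeros of $f$ on $\{x_0+iy:Y\le y\le bY\}$ lies between $c\sqrt K$ and $\sqrt K/c$, for all but a proportion $\eta$ of the forms $f\in\HH(K)$.
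\end{theorem}

\noindent\emph{Remark.} Theorem \ref{local} covers every fixed compact subarc of $\delta_1$, $\delta_2$ or $\delta_3$. In particular, the typical number of zeros on $\delta_3$ has order $\sqrt k$.

\section{Proof of Theorems \ref{main}, \ref{local}}\label{proof1}

In this section
\[
\sqrt K\le N\le K,\qquad H=N/\sqrt K,\qquad\text{so that}\quad 1\le H^2\le N.
\]
We always have $N/2\le\nu\le4N$. By \eqref{decay}, indices outside $[N/4,8N]$ contribute $O(e^{-c\sqrt K})$ to the sums below, and we omit them.

\subsection*{Moment estimates}

The following consequence of \eqref{pet} is proved in the Appendix.

\begin{lemma}\label{trace}
For all $m,n\ge1$ and every function $a$ of $k$,
\[
|\E\, a\la(m)\la(n)|\ll\|a\|_*\Big(1_{m=n}+\frac{\sqrt{mn}}{K^3}\Big).
\]
\end{lemma}

Together with \eqref{decay} it gives, uniformly in $x$,
\begin{equation}\label{second}
\E|S(\nu,x)|^2\ll H.
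\end{equation}
We also use the large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI}. It gives
\begin{equation}\label{sieve}
\E\Big|\sum_{\ell\le CK^2}b_\ell\la(\ell)\Big|^2\ll K^\ep\sum_\ell\|b_\ell\|_*^2 .
\end{equation}
In \cite{DI} the $b_\ell$ do not depend on $k$. The general case follows from $\sup|F|^2\ll\int(|F|^2+|F'|^2)$ on $[\frac12,3]$.

\begin{lemma}\label{off}
Let $1\le\Delta\le L$, and let $I$ be an interval of length $L$. Let
\[
Q=\sum a(m,n)\la(m)\la(n),\qquad\|a(m,n)\|_*\le1,
\]
where $m,n\in[N/4,8N]$, $m\in I$ and $0<|m-n|\le\Delta$. Then
\begin{align}
\E|Q|^2&\ll L\Delta\,(1+L\Delta/N)^2,\label{off1}\\
\E|Q|^2&\ll K^\ep L\Delta\,(1+\Delta^2/N).\label{off2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{hecke}, $Q=\sum a(dr,ds)\la(rs)$, summed over the triples $(d,r,s)$ for which $(dr,ds)$ is an admissible pair. Here $d\le\Delta$. Each $d$ occurs in $O(L\Delta/d^2)$ triples, so there are $O(L\Delta)$ triples in all.

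Fix $d$ and $\ell=rs$, so that $\sqrt\ell\asymp N/d$. The integer $r+s=\sqrt{4\ell+(r-s)^2}$ lies in an interval of length $O(\Delta^2/N)$. Hence there are $O(1+\Delta^2/N)$ pairs $(r,s)$. Applying \eqref{sieve} for each $d$ and adding the norms gives \eqref{off2}.

Now fix only $\ell$. The number $d\sqrt\ell$ lies within $\Delta$ of $I$, and $\sqrt\ell\gg N/\Delta$. So there are $O(1+L\Delta/N)$ values of $d$, and $O((1+L\Delta/N)^2)$ triples. Lemma \ref{trace} gives
\[
\E|Q|^2\ll L\Delta(1+L\Delta/N)^2+(L\Delta)^2N^2/K^3.
\]
Since $N\le K$, this proves \eqref{off1}.
\end{proof}

\begin{lemma}\label{diag}
Let $I\subset[N/4,8N]$ consist of $L$ consecutive integers, and put $\tau(I)=\sum_{n\in I}\tau(n)$. Then
\[
\E\Big|\sum_{n\in I}\la(n)^2-\La L\Big|^2\ll\tau(I)+K^\ep L^2/N .
\]
\end{lemma}

\begin{proof}
For coefficients independent of $k$, Lemma \ref{trace} gives
\begin{equation}\label{sq}
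\E\Big|\sum_\ell b_\ell\la(\ell^2)\Big|^2\ll\sum_\ell|b_\ell|^2+K^{-3}\Big(\sum_\ell\ell|b_\ell|\Big)^2 .
\end{equation}
Recall that $\sum\la(\ell^2)\ell^{-s}=L(s,\sym^2f)/\zeta(2s)$. Take the approximate functional equation \cite[Theorem 5.3]{IK}, with its weight written as a Mellin integral. Up to $O(1)$, it bounds $|L(\frac12+it,\sym^2f)|$ by $K^\ep(1+|t|)$ times a mean of absolute values of sums as in \eqref{sq}, with $b_\ell\ll\ell^{-1/2}$ and $\ell\le(K(1+|t|)^2)^{1+\ep}$. Hence
\[
\E|L(\tfrac12+it,\sym^2f)|^2\ll K^\ep(1+|t|)^{10}.
\]
Let $\La'=\sum\la(\ell^2)e^{-\ell/N}/\ell$. Moving its Mellin integral to the critical line gives $\E|\La-\La'|^2\ll K^\ep/N$.

Since $\la(n)^2=\sum_{\ell\mid n}\la(\ell^2)$, we have $\sum_{I}\la(n)^2-\La'L=\sum b_\ell\la(\ell^2)$, where
\[
b_\ell=\#\{n\in I:\ell\mid n\}-(L/\ell)e^{-\ell/N}.
\]
For $\ell\le L$ we have $b_\ell\ll1$, and for $\ell>L$ the first term is $0$ or $1$. Thus $\sum b_\ell^2\ll\tau(I)$. By Cauchy's inequality for $\ell\le8N$, and directly for $\ell>8N$,
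\[
\sum\ell|b_\ell|\ll N^{3/2}\tau(I)^{1/2}+LN\ll N^{3/2}\tau(I)^{1/2}.
\]
Now apply \eqref{sq}.
\end{proof}

\subsection*{The upper bound}

The principle that the mass of a holomorphic section controls its zeros goes back to \cite{NV,SZ,Ru}. We use it at all scales at once. A box $R$ times larger than the spacing of the zeros can hold about $R^2$ zeros, which is $R$ times the expected number of real ones. But it loses its mass with probability only about $R^{-2}$, so the sum over dyadic $R$ converges.

\begin{lemma}\label{upper}
Let $Z(N)$ be the number of zeros of $S(\cdot,x_0)$ in $[N,2N)$. For $1<\alpha<2$ there is $c>0$ such that
\[
\|Z(N)\|_\alpha\ll_\alpha\sqrt K\,(1+H^{-c}\log K).
\]
\end{lemma}

\begin{proof}
Fix a real even Schwartz function $g$ and $C_0\ge1$ such that $\int g=1$, $\widehat g$ is supported in $[-1,1]$, and $g\le0$ outside $[-C_0,C_0]$. One may take a multiple of $(1-t^2/C_0^2)\varphi(t)^2$, with $\widehat\varphi$ an even bump function on $[-\frac12,\frac12]$ and $C_0$ large.

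Bisect $[N,2N)$ repeatedly into half-open intervals. An interval $J$ of length $L=RH$ has \emph{level} $R$. There are $\sqrt K/R$ intervals of this level. We use the levels $1\le R\le c_0\sqrt K$. If $\nu_0$ is the left endpoint of $J$, define two boxes in the $(\nu,x)$ plane:
\begin{align*}
B&=\{\nu\in J,\ |x-x_0|\le C_0R/H\},\\
B^+&=\{|\nu-\nu_0|\le C_1RH,\ |x-x_0|\le C_1R/H\}.
\end{align*}
Here $C_1$ is large, and $c_0$ is then chosen small. Call $J$ \emph{good} if
\begin{equation}\label{good}
\sup_B|S|^2\ge c_1H/R,\qquad \frac1{|B^+|}\iint_{B^+}|S|^2\le HR^2,
\end{equation}
where $c_1$ is a small constant. Otherwise call it \emph{bad}.

\emph{Step 1: a good interval contains $O(R\min\{R,H\})$ zeros.}
Let $z_0=x_0+iy_0$ correspond to $(\nu_0,x_0)$, so that $y_0\asymp\sqrt K/H$. In the $z$ plane, $B$ lies in a disc $D(z_0,r)$ with $r=CR/H$. By the choice of $C_1$ and $c_0$, the disc $D(z_0,5r)$ lies in $B^+$ and has comparable area. By \eqref{S}, a suitable constant multiple $F$ of $f(z)e^{-i\ka z/y_0}$ satisfies
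\[
|F|=|S|e^{\ka\psi(y/y_0)},\qquad 0\le\ka\psi(y/y_0)\ll R^2\quad\text{on }B^+.
\]
By \eqref{good} and subharmonicity, $|F|^2\le He^{CR^2}$ on $D(z_0,4r)$. Also $|F(z_1)|^2\gg H/R$ at some $z_1\in B$. Jensen's formula in $D(z_1,3r)$ shows that $D(z_1,2r)$, and hence $B$, contains $O(R^2)$ zeros. If $R\ge H$, then $B$ contains at least $R/H$ integer translates of each zero on $J\times\{x_0\}$. The claim follows.

\emph{Step 2: bad intervals are rare.}
Put $\Delta=H/R$ and
\[
M=\frac1{LH}\int_J\int_{\mathbb R}|S(\nu,x_0+t/\Delta)|^2g(t)\,dt\,d\nu .
\]
The sign condition on $g$ gives $M\le CH^{-1}\sup_B|S|^2$. On the other hand, $LM=\sum a(m,n)\la(m)\la(n)$, where
\[
a(m,n)=e((m-n)x_0)\,\widehat g\Big(\frac{n-m}\Delta\Big)\frac1H\int_Jw_m(\nu)w_n(\nu)\,d\nu .
\]
By Proposition \ref{basic}, $\|a(m,n)\|_*\ll e^{-c\dist(m,J)/H}$. Also $a(n,n)\ge0$ for all $n$, and $a(n,n)\gg1$ for $n\in J$. Thus
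\[
LM\ge c\sum_{n\in J}\la(n)^2-|Q|,
\]
where $Q$ is the sum over $m\ne n$. If $\Delta\le1$, then $Q=0$. Otherwise split the range of $m$ into intervals of length $L$ and apply \eqref{off1}. Since $L\Delta=H^2\le N$, we get $\E|Q/L|^2\ll R^{-2}$.

Fix a small $\beta>0$. The first condition in \eqref{good} holds provided that
\[
\La\ge R^{-\beta},\qquad \sum_{n\in J}\la(n)^2\ge\tfrac12\La\,\#(J\cap\mathbb Z),\qquad |Q|\le c'LR^{-\beta},
\]
with $c'$ small. By \eqref{mom}, $\PP(\La<R^{-\beta})\ll_\beta R^{-2}$. By \eqref{second}, the second condition in \eqref{good} fails with probability $O(R^{-2})$. Lemma \ref{diag} and Chebyshev's inequality therefore give
\[
\PP(J\text{ is bad})\ll R^{2\beta}\Big(\frac1{R^2}+\frac{\tau(J)}{L^2}+\frac{K^\ep}N\Big).
\]
Let $b_R\in[0,1]$ be the proportion of bad intervals of level $R$. Averaging over $J$, we obtain
\begin{equation}\label{bR}
\|b_R\|_\alpha^\alpha\le\E b_R\ll R^{2\beta}\Big(\frac1{R^2}+\frac{\log K}{RH}+\frac{K^\ep}N\Big).
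\end{equation}

\emph{Step 3: summation over levels.}
Assign each zero to the smallest good interval that contains it. That interval has the lowest level, or one of its halves is bad. If some zero lies in no good interval, then an interval of the top level $R_*\asymp\sqrt K$ is bad. In that case $b_{R_*}\gg1$, and we use Proposition \ref{basic}(b). By Step 1,
\[
\frac{Z(N)}{\sqrt K}\ll1+\sum_R\min\{R,H\}\,b_R+H(\log K)\,b_{R_*}.
\]
Take $L^\alpha$ norms and insert \eqref{bR}, with $\beta,\ep$ small in terms of $2-\alpha$. In the sum over $R$, the first term of \eqref{bR} contributes $\sum_RR^{1-(2-2\beta)/\alpha}\ll1$. The second contributes two geometric series with largest terms at $R\asymp H$, whose total is
\[
O\big((\log K)^{1/\alpha}H^{1-(2-2\beta)/\alpha}\big).
\]
The third term and the top level contribute $O(K^{\beta+2\ep}HN^{-1/\alpha})$. This is $O(1)$, because $H\le N^{1/2}$ and $N\ge\sqrt K$.
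\end{proof}

All real zeros have $\nu<K$, and by Proposition \ref{basic}(b) only $O(\sqrt K\log K)$ of them have $\nu\le\sqrt K$. Summing Lemma \ref{upper} over $H=1,2,4,\dots$ proves the upper bound in Theorem \ref{main}(b). In Theorem \ref{local} the range of $\nu$ is covered by $O_b(1)$ dyadic intervals with $H\gg K^\eta$, so the upper bound there follows from Markov's inequality.

\subsection*{The lower bound}

We compare the integral of a function with the integral of its absolute value, as Hardy, Littlewood and Selberg did for the zeta function. Divide an interval $J$ into equal cells. Write $\av{\cdot}$ for the mean over $J$, and $\bar s$ for the function equal on each cell to the mean of $s$ on that cell.

\begin{lemma}\label{signs}
Let $s$ be real and continuous. If $\av{s^2}\ge m_2>0$, $\av{s^4}\le m_4$ and $\av{\bar s^2}\le m_2^3/(4m_4)$, then $s$ changes sign in a proportion at least $m_2^2/(3m_4)$ of the cells.
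\end{lemma}

\begin{proof}
By H\"older's inequality, $\av{|s|}\ge m_1:=m_2^{3/2}m_4^{-1/2}$. The cells without a sign change contribute at most $\av{|\bar s|}\le m_1/2$. If the other cells have proportion $\theta$, they contribute at most $\theta^{3/4}m_4^{1/4}$. Hence $\theta\ge2^{-4/3}m_2^2/m_4$.
\end{proof}

Fix $1<b\le2$ and $A\ge1$, and suppose that $H$ exceeds a fixed positive power of $K$. Take
\[
J=[N,bN],\qquad s(\nu)=H^{-1/2}S(\nu,x_0),
\]
with cells of length between $AH$ and $2AH$. The number of cells is $\asymp_b\sqrt K/A$.

\begin{lemma}\label{moments}
There are positive constants $c_2,C_2,C_3$, depending only on $b$, with the following properties.

{\rm(a)} Outside an event of probability $O_{A,b}(K^{-1/3})$, we have $\av{s^2}\ge c_2\La$ and $\av{\bar s^2}\le C_2\La/A$.

{\rm(b)} $\E\av{s^4}\ll1$.

{\rm(c)} If $K^{1/200}\le H\le K^{1/100}$, then $\av{s^4}\le C_3\La^2$ outside an event of probability $O(K^{-c})$.
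\end{lemma}

\begin{proof}
By \eqref{mom}, in (a) and (c) we may discard the event $\La<K^{-\ep}$.

(a) Both $\av{s^2}$ and $\av{\bar s^2}$ have the form $N^{-1}\sum a(m,n)\la(m)\la(n)$, with $\|a(m,n)\|_*\ll_{A,b} e^{-c|m-n|/H}$. Apply \eqref{off2} with $L\asymp N$ and $\Delta=2^jH$, and sum over $j$. The terms $m\ne n$ have mean square $O(K^\ep H/N)=O(K^{\ep-1/2})$.

For $\av{s^2}$, the diagonal coefficients are nonnegative, and they are $\gg1$ on $J$. For $\av{\bar s^2}$, note that the mean of $w_n$ over a cell $\mathcal C$ is $O(A^{-1}e^{-c\dist(n,\mathcal C)/H})$. So its diagonal coefficients are $O_b(1/A)$. It remains to apply Lemma \ref{diag} to $J$ and to $[N/4,8N]$, where the relative mean square error is $O(K^\ep/N)$.

(b) Write $s(\nu)^2=D(\nu)+Q(\nu)$, where $D=H^{-1}\sum\la(n)^2w_n^2$. Split $Q$ dyadically according to $\max\{|m-\nu|,|n-\nu|\}/H$, and apply \eqref{off1} with $L=\Delta=2^jH$. By \eqref{decay} and $H^2\le N$, we get $\|Q(\nu)\|_2\ll1$. Split $D$ into blocks of $\lceil H\rceil$ integers and apply Lemma \ref{diag}. This gives
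\begin{equation}\label{D}
0\le D(\nu)\le C\La+D_1(\nu),\qquad \E D_1(\nu)^2\ll K^\ep/H .
\end{equation}
Part (b) follows.

(c) Expand $s^4$ as a sum over quadruples $\mathbf n=(n_1,\dots,n_4)$. Those which split into two equal pairs contribute at most $3D^2$. In each of the others some index occurs exactly once; call their sum $U$. Put $W=K^\ep H$. Up to a negligible error,
\[
\av U=\frac1{NH}\sum_{\mathbf n}a(\mathbf n)\la(n_1)\cdots\la(n_4),\qquad\|a(\mathbf n)\|_*\ll1,
\]
summed over $O(NW^3)$ quadruples of diameter at most $W$. By \eqref{hecke}, each product is a sum of $O(K^\ep)$ terms $\la(\ell)$ with $\ell=n_1\cdots n_4/d^2$.

Let $r$ be the product of the primes which divide $n_1\cdots n_4$ exactly once. Then $r\mid\ell$. So $\mathbf n$ and $\mathbf n'$ can produce the same $\ell$ only if $r\mid n_1'\cdots n_4'$. Suppose that $n_1$ occurs once in $\mathbf n$, and let $n_1^\sharp$ be its squarefull part. A common prime factor of $n_1$ and $n_i$, $i>1$, divides $n_1-n_i\ne0$. Hence $r\ge n_1/(n_1^\sharp W^3)$.

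Given $\mathbf n$ and the differences $n_i'-n_1'$, the number of possible $n_1'$ is therefore
\[
\ll\tau(r)^2(N/r+1)\ll K^\ep W^3n_1^\sharp.
\]
Since $\sum_{n\le8N}n^\sharp\ll N^{3/2}$, there are $O(K^\ep W^9N^{3/2})$ such pairs $(\mathbf n,\mathbf n')$. Lemma \ref{trace} yields
\[
\E\av U^2\ll K^\ep\big(H^7N^{-1/2}+H^4N^4K^{-3}\big)\ll K^{-1/6}.
\]
Together with \eqref{D} and Markov's inequality, this proves (c).
\end{proof}

To prove Theorem \ref{main}(a), take $b=2$ and $A=\max\{1,4C_2C_3/c_2^3\}$. Let $H$ run over the powers of $2$ in $[K^{1/200},K^{1/100}]$. There are $\asymp\log K$ of them. Outside an event of probability $O(K^{-c})$, Lemmas \ref{signs} and \ref{moments} give $\gg\sqrt K$ sign changes in each interval $[N,2N]$, for both values of $x_0$. This proves (a), and with it the lower bound in (b).

In Theorem \ref{local} we may assume $b\le2$. The range $\ka/(2\pi bY)\le\nu\le\ka/(2\pi Y)$ contains an interval $[N,\sqrt bN]$ with $N$ an integral power of $\sqrt b$. Only $O_b(1)$ values of $N$ occur as $k$ varies. By Lemma \ref{moments}(b) and \eqref{mom}, the probability that $\av{s^4}>C\La^2$ tends to $0$ as $C\to\infty$, uniformly in $K$. Choose $C$ in terms of $b$ and $\eta$, then $A$ in terms of $C$, and apply Lemmas \ref{signs} and \ref{moments}(a). This completes the proof of both theorems. \qed

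\section{Scaling Near the Cusp}\label{cusp}

Above height $\sqrt k$ the bell of weights is narrower than the spacing of the integers, and the sizes of the individual coefficients matter. The logarithms of neighboring weights differ by about $y^2/k$, while $\log|\la(n)|$ fluctuates on the scale $\sqrt{\log\log k}$. The two effects balance at the height
\[
Y_k=\sqrt k\,(\log\log k)^{1/4}.
\]
Below there is no average over the weight. We choose $f$ uniformly in $\HH_k$, and $o(\cdot)$ refers to convergence in probability as $k\to\infty$.

\begin{theorem}\label{cross}
{\rm(a)} Suppose that $Y/Y_k\to\infty$ and $Y/k\to0$. Then $f$ has $(1+o(1))k/(4\pi Y)$ zeros with $y\ge Y$. All but $o(k/Y)$ of them are simple and real.

{\rm(b)} Under the same assumptions, for $j=1,2$,
\[
\sum_{\rho\in\delta_j,\ y_\rho\ge Y}y_\rho=\Big(\frac12+o(1)\Big)\sum_{y_\rho\ge Y}y_\rho .
\]

{\rm(c)} Let $Y=\theta Y_k$ with $\theta>0$ fixed. For every $\eta>0$ there is $c>0$ such that, for large $k$, all but a proportion $\eta$ of the forms have at least $ck/Y$ non-real zeros with $y\ge Y$.
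\end{theorem}

\noindent\emph{Remark.} Part (a) contains the whole range of prediction (2). Part (c) shows that the condition $Y/Y_k\to\infty$ cannot be replaced by $Y\ge CY_k$ for any constant $C$.

\section{Proof of Theorem \ref{cross}}\label{proof2}

Put
\[
N=\frac\ka{2\pi Y},\qquad\gamma=\frac\ka{N^2},\qquad\sigma=\sqrt{\log\log k}.
\]
Then $N\to\infty$, $4N\le k$ and $\gamma/\sigma\asymp(Y/Y_k)^2$.

Write $\la(p)=2\cos\theta_p$ with $0\le\theta_p\le\pi$. Then $\la(p^j)=\sin((j+1)\theta_p)/\sin\theta_p$. These polynomials in $\la(p)$ are orthonormal for the Sato--Tate measure. By \eqref{pet} and $|J_{k-1}(x)|\le(x/2)^{k-1}/(k-1)!$,
\begin{equation}\label{vert}
\E_k\la(n)=1_{n=1}+O(2^{-k}),\qquad n\le k.
\end{equation}

\begin{lemma}\label{ball}
For distinct primes $p_1,\dots,p_r$, angles $\phi_i$ and $0\le\eta\le1$,
\[
\PP_k\big(|\theta_{p_i}-\phi_i|\le\eta\text{ for all }i\big)\ll_r\prod_{i\le r}\Big(\eta+\frac{\log p_i}{\log k}\Big).
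\]
\end{lemma}

\begin{proof}
Let $D_i$ be the integer part of $\min\{1/\eta,\log k/(r\log p_i)\}$, or $1$ if that is zero. Majorize the $i$-th indicator by $CD_i^{-1}(F(\theta-\phi_i)+F(\theta+\phi_i))$, where $F$ is the Fej\'er kernel of degree $D_i-1$. This is a combination of the $\la(p_i^j)$, $j<D_i$, with bounded coefficients and constant term $O(1/D_i)$. Multiply and use \eqref{vert}.
\end{proof}

Lemma \ref{ball} does not exclude that $\la(p)$ vanishes for a positive proportion of the primes near a power of $k$. The next lemma does. It is proved in the Appendix from the automorphy of all symmetric powers.

\begin{lemma}\label{large}
For fixed $m\ge1$ and $\ep>0$, the sum $\sum_{k^\ep<p\le k}\la(p^m)/p$ tends to $0$ in probability.
\end{lemma}

Define an additive function $\xi$ by
\[
\xi(p^j)=\max\{\log|\la(p^j)|,\,-3\log\sigma\}.
\]
Then $\log|\la(n)|\le\xi(n)$ for every $n$. Put
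\[
\mu=\sum_{p^j\le4N}\frac{\xi(p^j)}{p^j}\Big(1-\frac1p\Big),\qquad V=\sum_{p^j\le k}\frac{\xi(p^j)^2}{p^j}.
\]
We have $\mu\ll\sigma^3$, and the Tur\'an--Kubilius inequality gives
\begin{equation}\label{TK}
\sum_{n\le4N}(\xi(n)-\mu)^2\ll NV.
\end{equation}

\begin{lemma}\label{size}
We have $\E_kV\ll\sigma^2$. Moreover, $\log|\la(n)|=\xi(n)$ for all but $o(N)$ integers $n\le4N$.
\end{lemma}

\begin{proof}
Lemma \ref{ball} gives $\PP_k(|\la(p)|\le\eta)\ll\eta+\log p/\log k$. Hence $\E_k\xi(p)^2\ll1+\sigma^2\log p/\log k$. The higher prime powers contribute $O(\sigma^2)$ to $V$. This proves the first claim.

For the second, it suffices to show that the sum of $p^{-j}$ over the prime powers $p^j\le k$ with $|\la(p^j)|<\sigma^{-3}$ is $o(1)$. For each fixed $p^j$ this inequality has probability tending to $0$, by Lemma \ref{ball}. Dominated convergence thus handles $j\ge2$. The primes $p\le k^\ep$ contribute $O(\sigma^{-1}+\ep)$ in the mean.

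For the remaining primes, choose a polynomial which is nonnegative on $[-2,2]$, is at least $1$ near $0$, and has Sato--Tate mean less than $\ep$. Expand it in the $\la(p^m)$. By Lemma \ref{large}, these primes contribute at most $\ep\log(1/\ep)+o(1)$. Let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}(a)]
Call $n$ \emph{dominant} if
\[
|\la(n)|>\sum_{m\ne n}|\la(m)|w_m(n).
\]
By Rouch\'e's theorem in the variable $q=e(z)$, the form then has exactly $n-1$ zeros with $\nu<n$, and none with $\nu=n$. If $n$ and $n+1$ are both dominant, there is exactly one zero with $n<\nu<n+1$. It is simple. It lies on $\delta_1$ if $\la(n)\la(n+1)<0$ and on $\delta_2$ otherwise, because $S(\cdot,0)$ or $S(\cdot,\frac12)$ changes sign. This way of detecting real zeros is due to \cite{GS}. It remains to prove that all but $o(N)$ integers $n\le2N$ are dominant.

For $n\le2N$ we have $w_m(n)\le e^{-3c_3\gamma|m-n|}$, with an absolute $c_3>0$. By \eqref{TK} and Lemma \ref{size}, all but $o(N)+O(NV/\gamma^2)=o(N)$ of these $n$ satisfy
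\begin{gather*}
\log|\la(n)|\ge\mu-c_3\gamma,\\
\xi(n+h)\le\mu+c_3\gamma|h|\qquad(h\ne0,\ 1\le n+h\le4N).
\end{gather*}
Here we summed Chebyshev's inequality over $h$. For such $n$, the terms with $m\le4N$ add up to at most $|\la(n)|\sum_{h\ne0}e^{-c_3\gamma|h|}$, and $\gamma\to\infty$. The terms with $m>4N$ add up to $O(e^{-c\ka})$, whereas $|\la(n)|\ge e^{-o(\ka)}$. So $n$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}(b)]
Let $g$ be the multiplicative function with $g(p^j)=\operatorname{sgn}\la(p^j)$, where $\operatorname{sgn}0=1$. Tao's theorem \cite[Theorem 1.3]{Ta} is uniform in $g$. It gives
\begin{equation}\label{tao}
\sum_{n\le N}\frac{g(n)g(n+1)}n=o(\log N),
\end{equation}
provided that, for each fixed $A$ and each Dirichlet character $\chi$,
\[
\inf_{|t|\le AN}\sum_{p\le N}\frac{1-\operatorname{Re}g(p)\bar\chi(p)p^{-it}}p\to\infty .
\]
Suppose this sum is bounded. Since $g^2=1$, so is $\sum_{p\le N}(1-\operatorname{Re}\chi^2(p)p^{2it})/p$. The Vinogradov--Korobov bounds for Dirichlet $L$-functions then force $t\ll1/\log N$, so the original sum is bounded at $t=0$ too. But by \eqref{vert} the signs $g(p)$ at any fixed set of primes are asymptotically independent and uniform. Hence the sum at $t=0$ tends to infinity in probability, and \eqref{tao} holds.

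The proof of (a) applies to every sequence $N'\le N$ that tends to infinity. So the expected proportion of non-dominant $n\le2N'$ tends to $0$ uniformly for $\log N\le N'\le N$. Summing dyadically, the non-dominant $n\le N$ have $\sum1/n=o(\log N)$.

The zero between two dominant indices $n,n+1$ has height at least $\ka/(2\pi(n+1))$. By \eqref{tao}, the left side in (b) is therefore at least $(\frac12+o(1))\frac\ka{2\pi}\log N$, for $j=1$ and for $j=2$. By \eqref{jensen} and (a), the sum over all zeros is at most $(1+o(1))\frac\ka{2\pi}\log N$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}(c)]
Now $\gamma\asymp_\theta\sigma$. We first prove a joint central limit theorem of Erd\H os--Kac type; compare \cite{LRS} for a fixed form. Let $P=k^{1/\sigma}$ and $V_0=\sum_{p\le P}\xi(p)^2/p$. We have
\[
\xi(p)^2\gg(\la(p)^2-1)^2=1+\la(p^2)+\la(p^4).
\]
By \eqref{vert}, $\sum_{p\le P}(\la(p^2)+\la(p^4))/p$ has bounded mean square. Using Lemma \ref{size}, we may therefore discard a proportion $\eta$ of the forms and assume that
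\[
\sigma^2\ll V_0\le V\ll_\eta\sigma^2,
\]
and that $\log|\la(n)|=\xi(n)$ for all but $o(N)$ integers $n\le4N$.

Fix such a form and choose $n$ uniformly in $[N/2,3N/4]$. Put $X_h=\xi(n+h)-\mu$. For fixed $h$, it differs from
\[
\sum_{p\le P}\xi(p)\big(1_{p\mid n+h}-1/p\big)
\]
by $O(\log^2\sigma)$ in the mean. Since $P=N^{o(1)}$, the joint moments of these sums agree, up to $o(1)$, with those for independent uniform residues $n\bmod p$. In that model, for fixed $B$, the vector indexed by $|h|\le B$ is a sum of independent centered vectors of size $O_B(\log\sigma)$. Its covariance matrix is $V_0I+O(\log^2\sigma)$. By the method of moments, the variables $X_h/\sqrt{V_0}$, $|h|\le B$, converge to independent standard Gaussians.

Consider the event
\begin{equation}\label{event}
X_0,X_3\in[10\gamma,\tfrac{41}4\gamma],\qquad X_h\le\gamma|h|/4\quad(h\ne0,3,\ h>-n).
\end{equation}
The Gaussian probability of the conditions with $|h|\le B$ is at least $c(\theta,\eta)>0$, uniformly in $B$. By \eqref{TK}, the conditions with $|h|>B$ and $n+h\le4N$ fail with total probability $O_{\theta,\eta}(1/B)$. Those with $n+h>4N$ hold automatically, since $\xi(m)\le\log m$. Taking $B$ large, we find $\gg N$ integers $n$ which satisfy \eqref{event}, and for which $\xi=\log|\la|$ at $n$ and $n+3$.

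Take such an $n$. Write $f=\sum a_mq^m$, and define $r$ by $|a_n|r^n=|a_{n+3}|r^{n+3}$. Then
\[
\log\frac{|a_{n+h}|r^{h}}{|a_n|}\le X_h-X_0-\frac h3(X_3-X_0)+\phi(h),
\]
where $\phi(h)=\ka\log(1+h/n)-\frac h3\ka\log(1+3/n)$. The function $\phi$ is concave, and $\phi(h)\sim-\ka h(h-3)/(2n^2)$ for fixed $h\ne0,3$. Hence $\phi(1),\phi(2)\le5\gamma$, and $\phi(h)\le-\frac34\gamma|h|$ for integers $h\notin[0,3]$. So the logarithm above is at most $-\gamma|h|/3$ for all $h\ne0,3$. It follows that
\[
\frac{f}{a_nq^n}=1\pm(q/r)^3+o(1)\qquad\text{uniformly for }r/2\le|q|\le2r .
\]
By Rouch\'e's theorem this annulus contains two zeros with non-real $q$. They lie above height $Y$, since $-\log r=\ka/n+O(\gamma)$. The annuli for different $n$ are disjoint, because in each of them the terms $n$ and $n+3$ are the two largest. This gives $\gg N$ non-real zeros.
\end{proof}

\section{Conclusion}\label{concl}

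The real zeros of a typical Hecke cusp form show the two regimes that Bleher and Di found for random polynomials. Where the weights are spread out, the number of real zeros has the order given by the Gaussian model. Near the cusp the law of the coefficients takes over, and it places the crossover at height $\sqrt k(\log\log k)^{1/4}$.

Three questions remain open. The first is the constant in \eqref{KR}; our route to it would need a central limit theorem for the short sums \eqref{S}, which four moments do not provide. The second is the unweighted form of Theorem \ref{cross}(b), which requires \eqref{tao} without logarithmic averaging. The third is to remove the exceptional forms, and the average over the weight in Theorems \ref{main} and \ref{local}.

\section{Appendix. Proof of Lemmas \ref{trace} and \ref{large}}

\begin{proof}[Proof of Lemma \ref{trace}]
For $mn>K^{10}$ the bound follows from \eqref{hecke}. Otherwise assume $\|a\|_*=1$ and put $h(u)=\Phi(u)a(1+Ku)$. By \cite[Corollary 8.2]{ILS},
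\[
\sum_{k\text{ even}}i^kh\Big(\frac{k-1}K\Big)J_{k-1}(x)\ll\frac K{\sqrt x}\Big|\int h(u)e^{iK^2u^2/(2x)}du\Big|+\frac x{K^4}\int v^4|\widehat h(v)|\,dv
\]
for real $h$, to which we may reduce. Integration by parts bounds the right side by
\[
O\big(Kx^{-1/2}(1+K^2/x)^{-3}+xK^{-4}\big).
\]
Insert this in \eqref{pet}, with $x=4\pi tK^2/c$ and $t=\sqrt{mn}/K^2$. With $|\mathrm{Kl}(m,n;c)|\le c$, the first term contributes
\[
\ll\sum_{c\ge1}(c/t)^{1/2}(1+c/t)^{-3}\ll t.
\]
With Weil's bound, the second contributes $O((mn)^{1/2+\ep}K^{-4})=O(t)$. Divide by the total mass, which is $\asymp K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{large}]
We use the duality argument of Duke and Kowalski \cite{DK}. Let $A_f(n)=\prod_{p\mid n}\la_f(p^m)$ for squarefree $n$, and $A_f(n)=0$ otherwise. For $f,g\in\HH_k$ and $X\ge2$ put
\[
G(f,g)=\sum_nA_f(n)A_g(n)e^{-n/X}.
\]
By \eqref{hecke}, $G(f,g)\ll X(\log X)^C$, where $C$ depends only on $m$.

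By Newton and Thorne \cite{NT}, $\sym^mf$ is a self-dual cuspidal automorphic representation of $GL_{m+1}$. Suppose that $\la_f(p^m)\ne\la_g(p^m)$ for some $p$. Then the Rankin--Selberg function $L(s,\sym^mf\times\sym^mg)$ is entire, and the convexity bound makes it $O((k(1+|s|))^C)$ for $\operatorname{Re}s\ge\frac34$; see \cite[Chapter 5]{IK}. The series $\sum A_f(n)A_g(n)n^{-s}$ is this function times an Euler product. By Deligne's bound, that product converges absolutely and is bounded in the same half-plane. Shifting the contour gives $G(f,g)\ll k^CX^{3/4}$.

Given $f$, the equation $\la_g(p^m)=\la_f(p^m)$ leaves at most $m$ values for $\la_g(p)$. By Lemma \ref{ball}, the forms $g$ which satisfy it at the first $r$ primes have probability $O_{m,r}((\log k)^{-r})$.

Let $k^\ep\le P\le k$ and $X=(2P)^j$, where $j$ is fixed and so large that $k^CX^{-1/4}\le1/k$. Then, for every $r$, the mean of $|G(f,g)|$ over $g$ is $O(X(\log k)^{C-r})$, uniformly in $f$. By Schur's test and duality,
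\[
\E_k\Big|\sum_{n\le X}b_nA_f(n)\Big|^2\ll X(\log k)^{C-r}\sum_n|b_n|^2 .
\]
Let $T$ be the sum of $\la(p^m)/p$ over $P<p\le\min\{2P,k\}$. Take $b_n=j!/n$ when $n$ is a product of $j$ distinct primes from this range, and $b_n=0$ otherwise. Then $\sum b_nA_f(n)=T^j+O(1/P)$ and $\sum b_n^2\ll1/X$. Choosing $r$ large gives $\E_k|T|\ll(\log k)^{-2}$. Summing over the $O(\log k)$ dyadic values of $P$ proves the lemma.
\end{proof}

\begin{thebibliography}{LMR}

\bibitem[BD]{BD} P. Bleher and X. Di, Correlations between zeros of non-Gaussian random polynomials, \emph{Int. Math. Res. Not.} (2004).

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, \emph{Invent. Math.} 70 (1982).

\bibitem[DK]{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} 139 (2000).

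\bibitem[GS]{GS} A. Ghosh and P. Sarnak, Real zeros of holomorphic Hecke cusp forms, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem[HS]{HS} R. Holowinsky and K. Soundararajan, Mass equidistribution for Hecke eigenforms, \emph{Ann. of Math.} 172 (2010).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[ILS]{ILS} H. Iwaniec, W. Luo and P. Sarnak, Low lying zeros of families of $L$-functions, \emph{Publ. Math. IH\'ES} 91 (2000).

\bibitem[Kh]{Kh} R. Khan, On the fourth moment of holomorphic Hecke cusp forms, \emph{Ramanujan J.} 34 (2014).

\bibitem[LW]{LW} Y.-K. Lau and J. Wu, A density theorem on automorphic $L$-functions and some applications, \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem[LMR]{LMR} S. Lester, K. Matom\"aki and M. Radziwi\l\l, Small scale distribution of zeros and mass of modular forms, \emph{J. Eur. Math. Soc.} 20 (2018).

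\bibitem[LRS]{LRS} F. Luca, M. Radziwi\l\l\ and I. Shparlinski, On the typical size and cancellations among the coefficients of some modular forms, \emph{Math. Proc. Cambridge Philos. Soc.} 166 (2019).

\bibitem[Ma]{Ma} K. Matom\"aki, Real zeros of holomorphic Hecke cusp forms and sieving short intervals, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem[NT]{NT} J. Newton and J. Thorne, Symmetric power functoriality for holomorphic modular forms, \emph{Publ. Math. IH\'ES} 134 (2021).

\bibitem[NV]{NV} S. Nonnenmacher and A. Voros, Chaotic eigenfunctions in phase space, \emph{J. Stat. Phys.} 92 (1998).

\bibitem[Ru]{Ru} Z. Rudnick, On the asymptotic distribution of zeros of modular forms, \emph{Int. Math. Res. Not.} (2005).

\bibitem[SZ]{SZ} B. Shiffman and S. Zelditch, Distribution of zeros of random and quantum chaotic sections of positive line bundles, \emph{Comm. Math. Phys.} 200 (1999).

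\bibitem[Ta]{Ta} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016).

\bibitem[Ze]{Ze} P. Zenz, Quantum variance for holomorphic Hecke cusp forms on the vertical geodesic, preprint, 2021.

\end{thebibliography}

\end{document}
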